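\documentclass[12pt,letterpaper]{amsart}
\usepackage[letterpaper,textwidth=6in,textheight=8.75in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[Spectral G\AA rding equations in unstable classes]
{Spectral G\aa rding Equations in Unstable Classes}
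\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve spectral G\aa rding equations of every degree $2\le d\le n$ on a
compact K\"ahler manifold without any stability hypothesis. A class of
positive volume contains exactly one solution for each smooth positive
density of the right mass. This solution is smooth outside a proper
analytic subset. The result covers the complex $k$-Hessian and Hessian
quotient equations in all $k$-big classes.

The analytic subset comes from a regularization theorem. Every closed
current that is positive for a spectral G\aa rding polynomial is a weak
limit of currents with analytic singularities, with arbitrarily small loss
of positivity. Its potential need not be quasi-plurisubharmonic, so the
theorem applies to all $k$-subharmonic potentials with $k\ge2$.
\end{abstract}
\maketitle

\section{Introduction}

This paper treats spectral G\aa rding equations in classes where they have
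no smooth solution. Fang and Ma \cite{FM} proved that, under the natural
compatibility condition, such an equation is smoothly solvable exactly when
the class has a smooth admissible representative. By \cite{CNX,FLZZ1}, this
amounts to a list of strict intersection inequalities. Fang and Ma ask what
happens to the solutions when the inequalities degenerate.
Fu--Li--Zhang--Zhang \cite{FLZZ2} gave an answer for semistable classes. We
allow the inequalities to fail altogether, as in the program of
Datar--Mete--Song \cite{DMS}.

The new case is $d<n$. There the natural potentials are not
quasi-plurisubharmonic (quasi-psh), and their polar sets need not be
pluripolar. Siu's theorem, Demailly's approximation and Kiselman's minimum
principle therefore do not apply to them.

\subsection{Positive currents and the regularization theorem}

Let $(X^n,\chi)$ be a compact connected K\"ahler manifold and
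$dV=\chi^n/\int_X\chi^n$. We identify real $(1,1)$-forms with Hermitian
matrices by means of $\chi$. Fix
\[
 G=\sum_{j=0}^dc_j\sigma_j,\qquad 2\le d\le n,\quad c_j\in\mathbb R,\quad c_d>0,
\]
where $\sigma_j$ is the $j$th elementary symmetric function of the
eigenvalues. We assume that $G$ is a G\aa rding polynomial. This means that
the derivatives of $s\mapsto G(sI)$ of orders $0,\dots,d-1$ have real roots,
and that their largest roots are nonincreasing. Let $\C$ be the component
of $\{G>0\}$ that contains $sI$ for large $s$.

Let $\theta$ be a smooth closed form in $\alpha\in H^{1,1}(X,\mathbb R)$, and
put $\theta_u=\theta+dd^cu$.

\begin{definition}\label{def}
A current $S=\theta_u$, $u\in L^1$, is \emph{$G$-positive} if
\begin{equation}\label{tangent}
 \mathcal T_H[S]:=G^{1/d}(H)+\partial G^{1/d}(H)[S-H]\ge0
\end{equation}
as a distribution, for every smooth form $H$ with values in $\C$.

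A current $T=\theta_\varphi$ is a \emph{model current} if $T-\eps\chi$ is
$G$-positive for some $\eps>0$, and $\varphi$ is quasi-psh with analytic
singularities. By this we mean that $\varphi$ is smooth outside its polar
set and that $\pi^*T=\omega+[D]$ on some modification $\pi:Y\to X$, with
$\omega$ smooth and $D$ an effective $\mathbb R$-divisor.
\end{definition}

For $G=\sigma_k$ we have $\C=\Gamma_k$, and \eqref{tangent} reads
$S\wedge H^{k-1}\wedge\chi^{n-k}\ge0$. So $u$ is $k$-subharmonic relative to
$\theta$ in the usual sense.

\begin{theorem}\label{thm:reg}
If $S$ is $G$-positive and $\eps>0$, then $S+\eps\chi$ is a weak limit of
model currents in its own class.
\end{theorem}

For quasi-psh potentials this is proved in \cite[Section~2.2]{FLZZ2}, where
the regularization of general $G$-positive currents is left as a problem.

\subsection{The main theorem}

A $G$-positive current has measure coefficients. We write $G(S)$ for the
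value of $G$ on its absolutely continuous part. Put
\[
 \vol(\alpha)=\sup\Bigl\{\int_XG(S)\,dV:\ S\in\alpha\text{ is $G$-positive}\Bigr\},
 \qquad \sup\emptyset=0.
\]
Call $\alpha$ \emph{$G$-big} if $\alpha-\eps[\chi]$ contains a $G$-positive
current for some $\eps>0$. Let $Z(\alpha)$ be the intersection of the polar
sets of all model currents in $\alpha$.

\begin{theorem}\label{main}
The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\alpha$ is $G$-big;
\item $\vol(\alpha)>0$;
\item $\alpha$ contains a model current.
\end{enumerate}
Suppose that they hold. Then $Z(\alpha)$ is a proper analytic subset, and
the following are true.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\vol(\alpha)$ is the supremum, over model currents $T\in\alpha$, of
the intersection numbers
\[
 \I(T):=\int_XG(T)\,dV
 =\frac1{[\chi]^n}\sum_jc_j\binom nj(\pi^*\alpha-[D])^j\cdot\pi^*[\chi]^{n-j}.
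\]
\item For every $f\in L^1$ with $f>0$ a.e.\ and $\int_Xf\,dV=\vol(\alpha)$,
exactly one $G$-positive current $S\in\alpha$ satisfies $G(S)=f$ a.e.
\item If $f$ is smooth and positive, then $S$ is smooth on
$X\setminus Z(\alpha)$, with values in $\C$. Its potential has at most
logarithmic poles along $Z(\alpha)$, and
$|S|_\chi\le C\dist(\cdot,Z(\alpha))^{-C}$ near $Z(\alpha)$.
\end{enumerate}
\end{theorem}

Every equation $P_x=0$ of \cite{FM} can be written as $G=f$ with $f$ smooth
and positive \cite[Section~3]{FM}. Call a current $S$ a \emph{subsolution}
if it is $G$-positive and $G(S)\ge f$.

\begin{corollary}\label{cor}
For every such equation and every $\alpha\in H^{1,1}(X,\mathbb R)$, there is
a least $t_*\in\mathbb R$ such that $\alpha+t_*[\chi]$ contains a
subsolution. That subsolution is unique. It is a smooth admissible solution
outside a proper analytic subset.
\end{corollary}

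\subsection{History}

The smooth theory for $d<n$ is due to Hou--Ma--Wu \cite{HMW},
Dinew--Ko{\l}odziej \cite{DK}, Sz\'ekelyhidi \cite{Sz} and Fang--Ma
\cite{FM}. For $d=n$ see Yau \cite{Yau} and Lin \cite{Lin}.

Unstable classes have been studied in top degree.
Boucksom--Eyssidieux--Guedj--Zeriahi \cite{BEGZ} solved the Monge--Amp\`ere
equation in big classes. The regularity of their solution is the subject of
Guyett--Mc\,Gowan \cite{GM}. For $G=\sigma_n$, part (a) is the Fujita
approximation theorem of Boucksom \cite{Bou}. For the $J$-equation, Liu
\cite{Liu} proved existence, uniqueness and partial regularity at the
minimal slope, confirming a conjecture of \cite{DMS}. We claim nothing new
for these two equations.

For $d<n$ the closest work is \cite{FLZZ2}. It proves existence, uniqueness
and smoothness off $Z(\alpha)$ for \emph{semistable} classes of positive
mass. Semistable means that $\alpha+\eps[\chi]$ has a smooth representative
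in $\C$ for every $\eps>0$. This hypothesis supplies smooth approximate
solutions and a quasi-psh barrier. Neither is given in a general $G$-big
class. From \cite{FLZZ2} we use only the statements on quasi-psh potentials
in Proposition~\ref{input}.

\subsection{Method of proof}

We first prove a sharp Morse inequality. A M\"obius transformation
approximates $G$ by G\aa rding polynomials of degree $n$, whose positive
currents are quasi-psh. We solve their equations on a resolution. Then we
combine the minimax theorem with the Cauchy--Schwarz argument of Chiose
\cite{Chi} and Popovici \cite{Pop}.

As in \cite{BDPP,WN}, a Morse inequality yields an orthogonality estimate.
That estimate is linear in the competing current, so it can be tested on
currents that are not quasi-psh. This gives (a) and (b).
Theorem~\ref{thm:reg} then follows from a fixed point version of Berman's
zero temperature limit \cite{Ber}.

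For (c) we use a smooth flow, in the spirit of \cite{PT}, with a singular
barrier as in Tsuji \cite{Tsuji}. The difficulty is the gradient bound. The
Liouville argument of \cite{DK} requires bounded oscillation. We prove
instead a weighted H\"older estimate, by a maximum principle for an integral
of sup-convolutions over all scales. The doubling of variables goes back to
Ishii--Lions \cite{IL}. The moving scale is inspired by \cite{Kis}, and the
gain from large scales by \cite{CV}. A weighted form of the computation in
\cite{HMW} then closes by interpolation. See \cite{GS,FLZZ2} for gradient
estimates based on stability.

\subsection{Open problems}

The potentials in Theorem~\ref{thm:reg} converge in $L^1$. We do not assert
that they can be chosen to decrease. We also leave open whether the
solution is singular at every point of $Z(\alpha)$.

\subsection{Organization}

Section~\ref{sec:pre} contains the preliminaries. Section~\ref{sec:vol}
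proves Theorem~\ref{thm:reg} and all of Theorem~\ref{main} except (c).
Section~\ref{sec:est} proves (c) and Corollary~\ref{cor}.
Section~\ref{sec:ex} gives two examples.

\section{Preliminaries}\label{sec:pre}

Integrals without a specified measure are taken against $dV$. We put
$G'=\partial_IG$.

\subsection{G\aa rding polynomials}

We use the following facts from \cite[Sections~2--3]{FM}.
\begin{itemize}
\item The set $\C$ is convex and invariant under semipositive increments.
\item On $\C$, the function $G^{1/d}$ is concave, $\partial G$ is positive
definite, $\tr\partial G^{1/d}\ge c>0$, and $\partial_I^jG>0$ for $j\le d$.
\item A multi-affine polynomial is G\aa rding as soon as its positivity set
has a component invariant under positive translations.
\end{itemize}

\begin{lemma}\label{alg}
\begin{enumerate}[label=\textup{(\roman*)}]
\item On $\C$ the trace is bounded below. For $\eps>0$, the function
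$G(A+\eps I)$ has a positive lower bound on $\C$ and tends to infinity with
$|A|$.
\item If $\mathcal K\subset\C$ is compact, then $G(A+Q)\to\infty$ as
$\tr Q\to\infty$, uniformly for $A\in\mathcal K$ and $Q\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity of $\partial_I^{d-1}G$ and $\partial_I^{d-2}G$ gives
$\sigma_1\ge-C$ and $\sigma_2\ge-C(1+|\sigma_1|)$. Hence
$|A|\le C(C+\tr A)$. All terms of the expansion of $G(A+\eps I)$ in $\eps$
are positive, and the last two give (i). For (ii), $Q$ dominates a rank one
form of trace $\tr Q/n$, and $G$ is affine in rank one directions.
\end{proof}

We need the following case of \cite[Theorem~1.1]{FM}; see also \cite{Lin}.

\begin{theorem}\label{smooth}
Suppose that a closed smooth form $\omega_0$ takes values in $\C$, and that
$f>0$ is smooth with $\int f=\int G(\omega_0)$. Then $[\omega_0]$ contains a
smooth form $\omega$ with values in $\C$ and $G(\omega)=f$.
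\end{theorem}

\subsection{Positive currents}

Each inequality \eqref{tangent} says that $u$ is a subsolution of a linear
elliptic equation with smooth coefficients. We take $u$ upper
semicontinuous. Hence $G$-positive potentials are stable under convex
combinations, bounded above suprema and $L^1$ limits. Taking $H=s\chi$ gives
$\Delta u\ge-C$, so they form an $L^1$-compact set modulo constants.

Since $d\ge2$, the matrices $\partial G(H)$ span the Hermitian matrices.
Thus $S$ has measure coefficients. By convex duality, $S$ is $G$-positive
exactly when $S_{\rm ac}\in\overline\C$ a.e.\ and its singular part takes
values in the recession cone of $\C$. For $0\le f\in L^1$ we then have
\begin{equation}\label{closed}
 G(S)\ge f\ \text{a.e.}\quad\Longleftrightarrow\quad
 \mathcal T_H[S]\ge f^{1/d}\ \text{for all }H.
\end{equation}
This condition is convex in $S$. It is closed under weak convergence of $S$
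and $L^1$ convergence of $f$.

Since $\Delta u$ is a measure, $u$ has a second-order $L^1$ Taylor expansion
almost everywhere \cite{ABC}, and this expansion computes $S_{\rm ac}$. So
absolutely continuous parts obey the chain rule. They also agree a.e.\ on
any set where the potentials agree.

\subsection{Model currents}

\begin{proposition}[{\cite[Lemma~2.5, Propositions~2.7 and 3.1]{FLZZ2}}]
\label{input}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For a model current $T$ there is a compact unitarily invariant set
$\mathcal K\subset\C$ such that, at each point off its poles, $T$ dominates
an element of $\mathcal K$.
\item If $u$ is quasi-psh and $\theta_u$ is $G$-positive, there are
quasi-psh $\varphi_j\downarrow u$ with analytic singularities, and
$\eps_j\downarrow0$, such that $\theta_{\varphi_j}+\eps_j\chi$ is
$G$-positive.
\item If $\alpha$ contains a model current, then it contains one,
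$\theta_{\psi_0}$, with polar set $Z(\alpha)$ and
$|\partial\psi_0|\le Ce^{-C\psi_0}$.
\end{enumerate}
\end{proposition}

The next lemma keeps track of a density. The gluing is that of \cite{Bou}.

\begin{lemma}\label{glue}
Let $u$ be quasi-psh, $g\ge0$ continuous and $\eps>0$. Suppose that
$\theta_u-\eps\chi$ is $G$-positive and $G(\theta_u-\eps\chi)\ge g$. Then
$\theta_u$ is a limit of model currents $T_j$ with $G(T_j)\ge g$ outside
sets whose volumes tend to zero.
\end{lemma}

\begin{proof}
Take finitely many coordinate balls $U_k$ and smooth functions
$\vartheta_k:U_k\to[-1,1]$. We require that $\vartheta_k=-1$ near
$\partial U_k$ and that the sets $\{\vartheta_k=1\}$ cover $X$. Let
$u_{k,r}$ be the convolution of $u$ at scale $r$ in these coordinates. For
small $r$, the form $\theta+dd^cu_{k,r}-\frac\eps2\chi$ lies in
$\C\cap\{G\ge g\}$. This follows from Jensen's inequality and the uniform
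continuity of $\theta,\chi,g$. Indeed, since $\theta_u\ge-C\chi$, freezing
the metric replaces the eigenvalues $\lambda$ by at least
$(1-o(1))\lambda-o(1)$. By convexity, this is compensated by adding
$o(1)\chi$.

Fix a small $\tau>0$. Choose $\varphi\ge u$ from
Proposition~\ref{input}(ii), with $\|\varphi-u\|_{L^1}\le\tau^2$ and
$\theta_\varphi-\frac\eps2\chi$ $G$-positive. We may assume $\varphi\le0$.
Choose $N$ large. Then choose $r$ so small that $u_{k,r}\le\varphi+\tau/2$
on $\{\varphi\ge-N\}$, by Hartogs' lemma. On this set take the regularized
maximum, of width $\tau/8$, of $\varphi$ and the functions
\[
 u_{k,r}+\tau\vartheta_k+3\tau\varphi/N.
\]
These functions do not contribute near $\partial U_k$ or near
$\{\varphi=-N\}$. So the maximum extends by $\varphi$ to a model potential,
which is $O(\tau)$-close to $u$ in $L^1$. The term $\varphi$ contributes
only on a set of volume $O(\tau)$. Elsewhere $G\ge g$, by convexity.
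\end{proof}

For a model current $T=\theta_\varphi$ put $\I'(T)=\int G'(T)$. If
$\theta+N\chi$ takes values in $\C$, with $N\ge0$, then
\begin{equation}\label{mass}
 0<\I(T)\le\I(\theta+N\chi),\qquad 0<\I'(T)\le\I'(\theta+N\chi).
\end{equation}
To see this, replace $\varphi$ in $T+N\chi$ by its regularized maximum with
$-j$. Apply Stokes' theorem to the resulting smooth form in $\C$, and let
$j\to\infty$.

\section{Volume and regularization}\label{sec:vol}

\subsection{A Morse inequality}

For large $K$ put
\[
 G_K(\lambda)=G(\mu)\prod_{i=1}^n\Bigl(1+\frac{\lambda_i}K\Bigr),\qquad
 \mu_i=\frac{\lambda_i}{1+\lambda_i/K},
\]
and let $\C_K=\{\lambda:\lambda_i>-K\text{ for all }i,\ \mu\in\C\}$.

\begin{lemma}\label{mobius}
$G_K$ is a symmetric multi-affine G\aa rding polynomial of degree $n$, with
component $\C_K\subset\C$. As $K\to\infty$, $G_K\to G$ coefficientwise, and
$\C_K$ eventually contains each compact subset of $\C$. Let $g_1>g\ge0$ be
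continuous on $X$ and let $\eps>0$. Then for large $K$,
\begin{equation}\label{compare}
 A\in\C_K,\quad G_K(A)\ge g_1(x)\quad\Longrightarrow\quad G(A+\eps I)\ge g(x).
\end{equation}
\end{lemma}

\begin{proof}
Since $G$ is multi-affine, so is $G_K$. The coefficient of $\sigma_n$ in
$G_K$ is $K^{-n}G(KI)>0$. For $\lambda_i>-K$, the number $\mu_i$ increases
with $\lambda_i$ and is at most $\min(\lambda_i,K)$. Thus $\C_K$ is
invariant under positive translations, hence connected, and it lies in
$\C$. Since the trace is bounded below on $\C$, no $\lambda_i$ approaches
$-K$ in $\C_K$. So $G_K$ is positive on $\C_K$ and vanishes on its boundary.
This proves the first assertion, and the second is clear.

For large $|A|$, \eqref{compare} follows from Lemma~\ref{alg}(i). For
bounded $|A|$, it follows from $G_K\to G$.
\end{proof}

\begin{proposition}\label{morse}
Let $T\in\alpha$ be a model current, $g\ge0$ a smooth function and $s\ge0$.
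Suppose that
\[
 \int g+s\,\I'(T)<\I(T).
\]
Then $\alpha-s[\chi]$ contains a current $S$ with quasi-psh potential such
that, for some $\eps>0$, $S-\eps\chi$ is $G$-positive and
$G(S-\eps\chi)\ge g$.
\end{proposition}

\begin{proof}
Choose $\eps>0$ so that the hypothesis still holds for $g_1=g+\eps$ and
$s_1=s+3\eps$. Take $\mathcal K$ from Proposition~\ref{input}(i). Fix $K$ so
large that $\mathcal K\subset\C_K$, that \eqref{compare} holds, and that
\begin{equation}\label{Kineq}
 \int g_1+s_1\int G_K'(T)<\int G_K(T).
\end{equation}

\emph{Passage to a resolution.} Write $\pi^*T=\omega+[D]$ on a K\"ahler
modification $(Y,\omega_Y)$. Let $L>0$ bound the eigenvalues on
$\mathcal K$, and put
\[
 \chi_\delta=\pi^*\chi+\delta\omega_Y,\qquad
 \omega_\delta=\omega+L\delta\omega_Y.
\]
If $\omega\ge\lambda\pi^*\chi$ on a subspace and $\lambda\le L$, then
$\omega_\delta\ge\lambda\chi_\delta$ there. By the min-max principle,
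$\omega_\delta$ takes values in $\C_K$ relative to $\chi_\delta$. We now
work on $(Y,\chi_\delta)$, with its volume form. For small $\delta$,
\eqref{Kineq} gives
\[
 b:=\int_YG_K(\omega_\delta)-\int_Yg_1>s_1J,\qquad
 J:=\int_YG_K'(\omega_\delta).
\]

\emph{Minimax.} Let $\mathcal S$ be the set of smooth $\tau\ge0$ for which
some smooth $\omega'\in[\omega_\delta]$ satisfies
\[
 \omega'-\tau\chi_\delta\in\C_K,\qquad G_K(\omega'-\tau\chi_\delta)\ge g_1.
\]
This set is convex. Taking traces shows that it is bounded in $L^1$.

Let $\rho>0$ be a smooth probability density. Theorem~\ref{smooth} gives
$\omega'\in[\omega_\delta]$ with $G_K(\omega')=g_1+b\rho$. The function
$t\mapsto G_K(\omega'-t\chi_\delta)$ is convex as long as its argument stays
in $\C_K$. It therefore lies above its tangent line at $0$, and it cannot
vanish before that line does. Hence $\tau=b\rho/G_K'(\omega')$ belongs to
$\mathcal S$. By Cauchy--Schwarz and Stokes' theorem,
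\[
 \int_Y\tau\rho=b\int_Y\frac{\rho^2}{G_K'(\omega')}\ge\frac bJ>s_1.
\]
The weak closure of $\mathcal S$ among measures is compact and convex. By
the minimax theorem it contains one $\tau$ with $\int\rho\,d\tau\ge s_1$ for
every $\rho$. Thus $\tau\ge s_1$ as a measure. Take a weak limit of the
corresponding forms $\omega'$ and use \eqref{closed}. We obtain a
$G_K$-positive current $S_Y\in[\omega_\delta]-s_1[\chi_\delta]$ with
$S_Y\ge-K\chi_\delta$ and $G_K(S_Y)\ge g_1$.

\emph{Return to $X$.} Put $S'=\pi_*(S_Y+K\delta\omega_Y+[D])$, so that
$S'\ge-K\chi$. By min-max again, the eigenvalues of $S'_{\rm ac}$ relative
to $\chi$ dominate those of $(S_Y)_{\rm ac}$ relative to $\chi_\delta$. So
$S'$ is $G$-positive, and $G(S'+\eps\chi)\ge g$ by \eqref{compare}. Its
class is $\alpha-s_1[\chi]+O(\delta)$. For small $\delta$, adding a smooth
closed form at least $2\eps\chi$ moves it to $\alpha-s[\chi]$.
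\end{proof}

Let $b(\alpha)$ be the supremum of $\I(T)$ over model currents in $\alpha$,
and put $b(\alpha)=0$ if there are none. Apply Proposition~\ref{morse} with
constant $g$, and then Lemma~\ref{glue}. For every model $T\in\alpha$ and
$s\ge0$ we get
\begin{equation}\label{morse2}
 b(\alpha-s[\chi])\ge\I(T)-s\,\I'(T).
\end{equation}
By \eqref{mass}, the nondecreasing function $t\mapsto b(\alpha+t[\chi])$ is
therefore locally Lipschitz.

\subsection{Orthogonality}

\begin{lemma}\label{orth}
Let $T\in\alpha$ be a model current with $\I(T)\ge b(\alpha)-\eta$, where
$0<\eta\le1$. There is $C$, depending only on $(X,\chi,\theta,G)$, such that
every $G$-positive $S\in\alpha$ satisfies
\[
 \int G(T)^{1-1/d}G(S)^{1/d}\le b(\alpha)+C\sqrt\eta.
\]
\end{lemma}

\begin{proof}
Fix $N\ge0$ with $\theta+N\chi\in\C$. For $0\le s\le1$, the current
$T_s=(1-s)T+s(\theta+N\chi)$ is a model current in $\alpha+sN[\chi]$. By
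\eqref{mass}, $\I(T_s)$ and $\I'(T_s)$ are uniformly bounded on $[0,1]$.
They are polynomials in $s$ of degree at most $d$, so their coefficients are
uniformly bounded. Now \eqref{morse2} gives
\[
 b(\alpha)\ge\I(T_s)-sN\I'(T_s)\ge\I(T)+s\int\partial G(T)[\theta-T]-Cs^2.
\]
Taking $s=\sqrt\eta$, we find
\begin{equation}\label{flux}
 \int\partial G(T)[\theta-T]\le C\sqrt\eta.
\end{equation}

Write $T=\theta_\varphi$ with $\varphi\le0$, and $S=\theta_u$. On
$U=\{\varphi>-\infty\}$ we have $\partial G(T)[\,\cdot\,]\,dV=\cdot\wedge\Xi$,
where $\Xi$ is a smooth closed positive form of finite mass. We claim that
\begin{equation}\label{pair}
 \int_U(dd^cu)_{\rm ac}\wedge\Xi\le0.
\end{equation}

Let $\vartheta$ be smooth, convex and nondecreasing, with $\vartheta=0$ on
$(-\infty,-1]$ and $\vartheta(0)=1$. The functions
$\vartheta_R=\vartheta(\varphi/R)$ have compact support in $U$ and increase
to $1$. They satisfy $dd^c\vartheta_R\ge-C_T\chi/R$ and
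$\int dd^c\vartheta_R\wedge\Xi=0$. Hence $dd^c\vartheta_R\wedge\Xi$ has total
variation $O(1/R)$.

By \eqref{tangent} with $H=T$, the measure $dd^cu\wedge\Xi$ has an
integrable lower bound on $U$. So does $dd^cu_j\wedge\Xi$, where
$u_j=\max(u,-j)$. Since $u_j$ is bounded,
\[
 \int_Udd^cu_j\wedge\Xi=\lim_{R\to\infty}\int u_j\,dd^c\vartheta_R\wedge\Xi=0.
\]
The singular part of this measure is nonnegative. Its absolutely continuous
part is $1_{\{u>-j\}}(dd^cu)_{\rm ac}\wedge\Xi$. Letting $j\to\infty$ proves
\eqref{pair}.

Finally, concavity gives
\[
 d\,G(T)^{1-1/d}G(S)^{1/d}\le d\,G(T)+\partial G(T)[S_{\rm ac}-T].
\]
Integrate, and use \eqref{flux} and \eqref{pair}.
\end{proof}

\begin{proposition}\label{fujita}
For every class, $\vol(\alpha)=b(\alpha)$.
\end{proposition}

\begin{proof}
Clearly $b\le\vol$. Let $S\in\alpha$ be $G$-positive, and suppose first that
$b=b(\alpha)>0$. Let $\rho$ be a smooth probability density. By
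Proposition~\ref{morse} with $s=0$ and Lemma~\ref{glue}, there are model
currents $T_j\in\alpha$ with $G(T_j)\ge(b-1/j)\rho$ outside sets of volume
tending to zero. In particular $\I(T_j)\to b$. Lemma~\ref{orth} gives
\[
 \int\rho^{1-1/d}G(S)^{1/d}\le b^{1/d}.
\]
Since $\rho$ is arbitrary, $L^d$ duality yields $\int G(S)\le b$.

In general, put $t_0=\inf\{t\ge0:b(\alpha+t[\chi])>0\}$. We have shown that
\[
 \int G(S+t\chi)\le b(\alpha+t[\chi])\qquad(t>t_0).
\]
If $t_0>0$, the right side tends to zero as $t\downarrow t_0$, by
continuity. This contradicts Lemma~\ref{alg}(i). So $t_0=0$, and letting
$t\downarrow0$ finishes the proof.
\end{proof}

\subsection{Weak solutions and regularization}

Let $\mathcal Q$ be the $L^1$ closure of the set of potentials of model
currents in $\alpha$. By Lemma~\ref{glue}, it is also the closure of the set
of quasi-psh $u$ such that $\theta_u-\eps\chi$ is $G$-positive for some
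$\eps>0$. In particular $\mathcal Q$ is convex.

\begin{proof}[Proof of Theorem~\ref{main}, except \textup{(c)}]
Lemma~\ref{alg}(i) gives (i)$\Rightarrow$(ii). Proposition~\ref{fujita}
gives (ii)$\Rightarrow$(iii) and (a). The implication
(iii)$\Rightarrow$(i) is part of Definition~\ref{def}.

For (b), choose smooth $g_j\ge0$ with $g_j\to f$ in $L^1$ and
$\int g_j<\vol(\alpha)$. Apply Proposition~\ref{morse} with $s=0$, and pass
to a limit by \eqref{closed}. We get $u\in\mathcal Q$ with
$G(\theta_u)\ge f$. Equality holds by the definition of $\vol$.

Let $\theta_{u'}$ be another solution. The function $w=\log(e^u+e^{u'})$ is
a supremum of convex combinations of $u$ and $u'$, plus constants. So
$\theta_w$ is $G$-positive. With $p=e^{u-w}$, its absolutely continuous part
is
\[
 p(\theta_u)_{\rm ac}+(1-p)(\theta_{u'})_{\rm ac}
 +p(1-p)\,d(u-u')\wedge d^c(u-u').
\]
Thus $G(\theta_w)\ge f$, with strict inequality where $du\ne du'$. Since
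$\int f=\vol(\alpha)$, we have $du=du'$ a.e. Both functions lie in
$W^{1,1}$, so $u-u'$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Write $S+\eps\chi=\theta_v$, and let $\alpha$ be its class. By
Lemma~\ref{alg}(i), $G(\theta_v)\ge c>0$. Put $b=\vol(\alpha)$. We must show
that $v\in\mathcal Q$.

Fix a continuous $h>v$ and $\beta>0$. On the compact convex set
$\mathcal Q_0=\{u\in\mathcal Q:\int u=0\}$, consider the correspondence
\[
 u\longmapsto\Bigl\{u'\in\mathcal Q_0:\
 G(\theta_{u'})\ge b\,e^{\beta(u-h)}\Big/\!\int e^{\beta(u-h)}\Bigr\}.
\]
Its values are nonempty by the preceding proof. By \eqref{closed} they are
convex and the graph is closed. The Kakutani--Fan--Glicksberg theorem gives
a fixed point. After adding a constant, we obtain $u_\beta\in\mathcal Q$
with
\[
 G(\theta_{u_\beta})=b\,e^{\beta(u_\beta-h)},\qquad\int e^{\beta(u_\beta-h)}=1.
\]
In particular, $\{u_\beta>h+\delta\}$ has volume at most
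$e^{-\beta\delta}$.

The current with potential $\max(u_\beta,v)$ has $G$-mass at most
$b=\int G(\theta_{u_\beta})$. Therefore
\[
 c\int_{\{u_\beta<v\}}dV\le\int_{\{u_\beta<v\}}G(\theta_v)
 \le\int_{\{u_\beta<v\}}G(\theta_{u_\beta})\le b\,e^{-\beta\min(h-v)}.
\]
These two volume bounds keep the added constants bounded as
$\beta\to\infty$. A subsequential limit $u\in\mathcal Q$ satisfies
$v\le u\le h$. Now let $h$ decrease to $v$.
\end{proof}

\section{A priori estimates and regularity}\label{sec:est}

Assume that $\alpha$ is $G$-big and that $f>0$ is smooth, with
$\int f=\vol(\alpha)$. Let $S$ be the solution from
Theorem~\ref{main}(b), and put $Z=Z(\alpha)$. Constants in this section are
independent of time.

\subsection{The flow}

For every Hermitian matrix $A$ define
\[
 F(x,A)=\sup\{s:A-sI\in\C,\ G(A-sI)\ge f(x)\}.
\]
This is a smooth concave function of $(A,f^{1/d})$, with bounded derivative
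in the second variable. Moreover $\partial F>0$ and $\tr\partial F=1$. We
solve
\begin{equation}\label{flow}
 \dot u=F(x,\theta_u),\qquad u(\cdot,0)=0.
\end{equation}
Put $\mathcal L=\partial F[dd^c\,\cdot\,]$ and $\Box=\partial_t-\mathcal L$.

At a given point we use holomorphic normal coordinates in which $\theta_u$
is diagonal, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Then
$\partial F$ is diagonal, with entries $0<a_1\le\dots\le a_n$. Write
$|\partial\phi|_a^2=\sum a_i|\phi_i|^2$.

The maximum principle gives $|\dot u|\le C$. Hence $\Delta u\ge-C$, and
$|\lambda_i|\le C\lambda_1$ when $\lambda_1\ge1$. Concavity gives
$\mathcal Lu\le\dot u-F(x,\theta)\le C$.

\begin{lemma}\label{eigen}
Suppose that $\lambda_1\ge1$ at the given point. The local function
$\tilde\lambda=(\theta_u)_{1\bar1}/\chi_{1\bar1}$ touches $\lambda_1$ from
below there, and
\[
 \Box\log\tilde\lambda\le C+\sum_i\Bigl(a_1+a_i\frac{|\lambda_i|}{\lambda_1}\Bigr)
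 |\partial_i\log\tilde\lambda|^2.
\]
\end{lemma}

\begin{proof}
Apply $\partial_1\partial_{\bar1}$ to \eqref{flow}. Use joint concavity, the
second derivative formula for spectral functions, and the identity
$\partial_1(\theta_u)_{i\bar1}=\partial_i\tilde\lambda$. This gives
\[
 \Box\tilde\lambda\le C\lambda_1-\sum_{\lambda_i<\lambda_1}
 \frac{a_i-a_1}{\lambda_1-\lambda_i}|\partial_i\tilde\lambda|^2.
\]
Now use $\lambda_1/(\lambda_1-\lambda_i)\ge1-|\lambda_i|/\lambda_1$, and note
that $a_i=a_1$ when $\lambda_i=\lambda_1$.
\end{proof}

It follows that $\lambda_1\le Ce^{Ct}$. Wherever $\theta_u$ is bounded,
\eqref{flow} is concave and uniformly parabolic. The complex Evans--Krylov
estimate \cite[Section~5]{TWWY} and Schauder theory then give all interior
higher estimates. So the flow exists for all time.

Let $M(t)=\sup_Xu(\cdot,t)$.

\begin{lemma}\label{speed}
We have $M(t+\tau)\le M(t)+M(\tau)$ and $M(t)/t\to0$. The averages
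$\bar\omega_t=t^{-1}\int_0^t\theta_{u(\tau)}\,d\tau$ converge weakly to $S$.
\end{lemma}

\begin{proof}
Subadditivity follows from the comparison principle. So $M(t)/t$ has a limit
$m_0$. Since $\Delta u\ge-C$, we have $\int(M-u)\le C$. Thus $u/t\to m_0$ in
$L^1$.

By concavity, $F(x,\bar\omega_t)\ge u/t$. By \eqref{closed}, every weak
limit $S'$ of $\bar\omega_t$ is such that $S'-m_0\chi$ is $G$-positive and
$G(S'-m_0\chi)\ge f$. Since $\int f=\vol(\alpha)$, this forces $m_0\le0$.

Write $S=\theta_\varphi$ with $\sup\varphi=0$. By \eqref{closed}, a smooth
function $\phi$ that touches $\varphi$ from above has $F(x,\theta_\phi)\ge0$
at the contact point. The maximum principle gives $u\ge\varphi$, so
$m_0\ge0$. Hence $m_0=0$, and $S'=S$ by uniqueness.
\end{proof}

\subsection{\texorpdfstring{The relative $L^\infty$ estimate}{The relative L-infinity estimate}}

Take $\psi_0\le0$ from Proposition~\ref{input}(iii). By
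Proposition~\ref{input}(i) and Lemma~\ref{alg}(ii), there are
$\eps_0\in(0,1)$ and $L>0$ such that, on $X\setminus Z$,
\begin{equation}\label{ray}
 F(x,\theta_{\psi_0}-\eps_0\chi+Q)\ge2\eps_0\qquad(Q\ge0,\ \tr Q\ge L).
\end{equation}

\begin{proposition}\label{C0}
We have $u\ge M(t)+\psi_0-C$.
\end{proposition}

\begin{proof}
Put $\mathcal D(t)=M(t)+\sup_X(\psi_0-u)$, and fix $t_0$. Choose $L'\ge1$
with $\eps_0n(L')^{1/n}\ge L$. For a uniform $N$, the set
$U=\{u(\cdot,t_0)\le M(t_0)-N\}$ has volume at most $1/(3L')$. So there is a
smooth probability density $0<\rho\le L'+2$ with $\rho\ge L'$ on $U$. By
\cite{Yau}, the equation $(\chi+dd^c\phi)^n=\rho\chi^n$ has a smooth
$\chi$-psh solution with $-C_1\le\phi\le0$, where $C_1$ is uniform. By
\eqref{ray}, the function $\psi'=\psi_0+\eps_0\phi$ satisfies
$F(x,\theta_{\psi'})\ge2\eps_0$ on $U\setminus Z$.

Consider the maximum of $\psi'+\eps_0(t-t_0)-u$ on $X\times[t_0,t_0+\tau]$.
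At a maximum point with $t>t_0$ and $x\in U$, we would have both
$\dot u\le\eps_0$ and $\dot u\ge2\eps_0$. So either $t=t_0$, or $x\notin U$
and $u\ge M(t_0)-N-C\tau$. Hence
\[
 \mathcal D(t_0+\tau)\le\max\{\mathcal D(t_0),N+C\tau\}+C_1+M(\tau)-\eps_0\tau.
\]
By Lemma~\ref{speed} we can fix $\tau$ with $C_1+M(\tau)\le\eps_0\tau$.
Iteration bounds $\mathcal D$.
\end{proof}

With this $\tau$, put $m(t)=\tau^{-1}\int_t^{t+\tau}M$. Then $|m-M|\le C$
and $m'\le\eps_0$. Let $\psi=(1+\delta)\psi_0$, with $\delta>0$ so small
that $\theta_\psi\ge\theta_{\psi_0}-\eps_0\chi$. Set
\[
 v=u-m-\psi+C_0,
\]
with $C_0$ so large that $v\ge1+\delta|\psi_0|$. Then $v\to\infty$ at $Z$,
and $v\le C(1+|\psi_0|)$. For some $\nu\ge1$,
\begin{equation}\label{barrier}
 M-u\le\nu v,\qquad|\partial\psi|\le e^{\nu v},\qquad\Box v\ge\eps_0-La_1.
\end{equation}
The last inequality follows from \eqref{ray} and concavity:
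\[
 \Box v=\dot u+\partial F[\theta_\psi-\theta_u]-m'
 \ge F(x,\theta_\psi+Le_1e_1^*)-La_1-\eps_0.
\]

\subsection{The H\"older estimate}

Fix a smooth function $\sd(x,y)$ that equals the squared distance near the
diagonal and is positive off it. We normalize it to be $|x-y|^2$ to leading
order in normal coordinates.

The next lemma compares the equation at two points while the scale $e^s$ is
allowed to move. The factor $\min(a_j,a_k)$ in it is essential.

\begin{lemma}\label{twopoint}
Fix $(x_0,t_0)$, with coordinates $z$ as above. Let $y_0\in X$, $s\le0$,
$\ell\in\mathbb C^n$ and $l(z)=2\operatorname{Re}\sum\ell_iz_i$. Put
$\sd_0=\sd(x_0,y_0)$ and $\sd_k=\partial_{z_k}\sd(z,y_0)|_{z=0}$ for
$1\le k\le n$. There is a map $y(z)$ with $y(0)=y_0$, complex affine in a
chart and with uniformly bounded differential, such that
\[
 \tilde w=u(y(z),t)-u(z,t)-e^{-2s-2l(z)}\sd(z,y(z))
\]
satisfies, at $(x_0,t_0)$,
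\[
 \Box\tilde w\le Ce^{2s/3}+Ce^{-2s}\Bigl(\sd_0+
 \sum_{j,k}\min(a_j,a_k)|\ell_j|^2|\sd_k|^2+\sd_0^2\sum_ka_k|\ell_k|^4\Bigr).
\]
\end{lemma}

\begin{proof}
If $\sd_0$ exceeds a small fixed constant, take $y(z)=y_0$. Then
$\Box\tilde w\le Ce^{-2s}(1+\sum a_k|\ell_k|^2)$, which suffices.

Otherwise let $\xi$ be the coordinate vector of $y_0$. Put
$m_i=e_i+2\ell_i\xi$ and
\[
 \mathcal E=\sum_{j,k}\min(a_j,a_k)|\ell_j|^2|\xi_k|^2+|\xi|^4\sum_ka_k|\ell_k|^4.
\]
We claim that some unitary matrix $U$ satisfies
\begin{equation}\label{GS}
 \sum_ia_i|Ue_i-m_i|^2\le C\mathcal E.
\end{equation}
Let $i_0$ be the largest index with $|\xi||\ell_{i_0}|\ge c_n$, where $c_n$
is a small dimensional constant. Put $i_0=0$ if there is no such index.
Apply the Gram--Schmidt process to $m_n,\dots,m_{i_0+1}$, in this order, and
complete the resulting frame arbitrarily. For $i>i_0$,
\begin{align*}
 |Ue_i-m_i|&\le C\sum_{j\ge i}|\langle m_i,m_j\rangle-\delta_{ij}|\\
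 &\le C\sum_{j\ge i}\bigl(|\ell_i||\xi_j|+|\ell_j||\xi_i|+|\xi|^2|\ell_i||\ell_j|\bigr),
\end{align*}
and $a_i=\min(a_i,a_j)$ in this sum. For $i\le i_0$, use
$|Ue_i-m_i|^2\le C(1+|\xi|^4|\ell_i|^4)$ and
$a_i\le Ca_{i_0}|\xi|^4|\ell_{i_0}|^4$. This proves \eqref{GS}.

Change $U$ by $O(|\xi|^2)$ to an isometry $T_{x_0}X\to T_{y_0}X$, and set
$y(z)=\xi+Uz$. The pullback $\tilde A$ of $\theta_u(y_0)$ has the same
eigenvalues as $\theta_u(y_0)$. So concavity gives
\[
 \partial F[\tilde A-\theta_u(x_0)]\ge\dot u(y_0)-\dot u(x_0)-C|\xi|.
\]
Subtracting the contribution of $\theta$ and using Young's inequality, we
get
\begin{align*}
 \Box\bigl(u(y(z),t)-u(z,t)\bigr)
 &\le C|\xi|+C\sum_ia_i\bigl(|Ue_i-m_i|+|\xi||\ell_i|\bigr)\\
 &\le Ce^{2s/3}+Ce^{-2s}(|\xi|^2+\mathcal E).
\end{align*}

Next write $\sd(z,y)=|y-z|^2+\mathsf r(z,y)$, where $\mathsf r$ vanishes to
fourth order at the origin. The function $e^{-2l}|y(z)-z|^2$ is the squared
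norm of the holomorphic map $e^{-2\sum\ell_iz_i}(y(z)-z)$. So its
$i\bar i$ derivative at $0$ is $|Ue_i-m_i|^2$. The $i\bar i$ derivative of
$e^{-2l}\mathsf r(z,y(z))$ is at most
\[
 C(|\xi|^2+|\xi|^3|\ell_i|+|\xi|^4|\ell_i|^2)\le C(|\xi|^2+|\xi|^4|\ell_i|^4).
\]
Thus $\Box\tilde w\le Ce^{2s/3}+Ce^{-2s}(|\xi|^2+\mathcal E)$. Finally,
$|\xi|^2\le C\sd_0$ and $|\xi_k|\le|\sd_k|+C|\xi|^3$.
\end{proof}

\begin{proposition}\label{holder}
There are $\gamma\in(0,1)$ and $C$ such that, for $x\notin Z$ and $y\in X$,
\[
 u(y,t)-u(x,t)\le Ce^{Cv(x,t)}\dist(x,y)^\gamma.
\]
\end{proposition}

\begin{proof}
For $s\le0$ put
\[
 w(x,t,s)=\max_y\bigl[u(y,t)-u(x,t)-e^{-2s}\sd(x,y)\bigr],
\]
and put $w(x,t,s)=w(x,t,0)$ for $s\ge0$. This is nondecreasing in $s$, and
$0\le w\le\nu v$. Define
\[
 W=\int_{\mathbb R}\Theta(w)e^{-\eps s}\,ds,\qquad
 \Theta(w)=w^qe^{\kappa w/(4\nu)}.
\]
We will choose $q\ge5$ large, then $\eps$ small, then $\kappa\ge6\nu$ large.
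The integral converges, since $u$ is smooth and so $w=O(e^{2s})$.

It suffices to prove that $W\le Ce^{\kappa v}$. Indeed, monotonicity gives
$w^qe^{-\eps s}\le\eps W$ for each $s$. Choosing $e^{2s}=\dist(x,y)$ for
nearby points gives the proposition with $\gamma=\eps/(2q)$. For distant
points it follows from \eqref{barrier}.

Suppose that $We^{-\kappa v}$ has a large maximum $K$ on
$(X\setminus Z)\times[0,t_1]$, attained at $(x_0,t_0)$. Then $t_0>0$. We
compute at this point. Constants without subscripts do not depend on $q$,
$\eps$, $\kappa$ or $K$. We write $C_\kappa$ for constants that may depend
on $q$, $\eps$ and $\kappa$.

\smallskip
\emph{Step 1: a probability measure on scales.} Let
$d\PP=W^{-1}\Theta(w)e^{-\eps s}ds$, with expectation $\E$. Where $w>0$, put
\[
 B=\frac{\Theta'}\Theta=\frac qw+\frac\kappa{4\nu},\quad
 \beta=B\,\partial_sw,\quad\varrho=e^sB^{-1/2},\quad\phi=1+\frac B{2\kappa}.
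\]
Put $\varrho=0$ where $w=0$. We have $B\ge1$ and
$\phi\ge\phi_0:=1+1/(8\nu)$. The functions $\Theta$, $\phi^2\Theta$ and
$e^{-s}\varrho$ are nondecreasing in $s$. Since $w\le\nu v$,
\begin{equation}\label{small}
 B^2\Theta/W\le C_\kappa K^{-1}e^{-\kappa v/2}.
\end{equation}
Since $\beta\Theta=\partial_s\Theta$, integration by parts gives
\begin{equation}\label{beta}
 \E\beta=\eps,\qquad\E[\beta1_{s>s'}]\le\eps\,\PP(s>s')\quad(s'\in\mathbb R).
\end{equation}

Choose maximizers $y_s$ measurably, and use the notation of
Lemma~\ref{twopoint}. For a.e.\ $s<0$ we have
$\partial_sw=2e^{-2s}\sd_0$. Put $N_k=-Be^{-2s}\sd_k$ for $s\le0$, and
extend it constantly to $s\ge0$. Then
\begin{equation}\label{dictionary}
 \sd_0=\tfrac12\beta\varrho^2,\qquad\sd_k=-\varrho^2N_k,\qquad
 |N|^2\le C\beta\varrho^{-2}\qquad(s<0).
\end{equation}
For $s\le-1$, testing with $y_s$ gives $w(s+1)\ge w(s)+\frac14\partial_sw$.
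All derivatives of $\Theta$ are nonnegative, and
$\Theta''\ge\frac12B^2\Theta$. Hence
\begin{equation}\label{square}
 \beta^2\Theta(w(s))\le C\,\Theta(w(s+1))\qquad(s\le-1).
\end{equation}

\smallskip
\emph{Step 2: the scale of each direction.} Put
\[
 p_i=\kappa v_i,\qquad h_i=\max\{|p_i|,2\kappa|\partial\psi|,1\},\qquad
 s_i=\sup\{s\le0:\varrho h_i\le1\},
\]
and
\[
 \zeta_i=\min(1,e^{s-s_i}),\qquad\Gamma_i=h_i^2\,\E[\phi^21_{s>s_i}].
\]
Then $s_i\ge-\log h_i$. Moreover, $\varrho h_i\le\zeta_i$ for $s\le s_i$,
and $\varrho h_i\ge1$ for $s_i<s<0$. Monotonicity of $\phi^2\Theta$ and
\eqref{square} give
\begin{equation}\label{tail}
 h_i^2\,\E\bigl[(\phi^2+\beta^21_{s\le-1})\zeta_i\bigr]\le C\Gamma_i.
\end{equation}

Let $R=\eps^{-1/2}$, and define
\[
 \ell_i(s)=-\frac{p_i}\eps\bigl(1-e^{\eps(s-s_i+R)}\bigr)_+.
\]
With a prime denoting $\partial_s$, we have
\begin{equation}\label{ell}
 \ell_i'-\eps\ell_i=p_i1_{s<s_i-R},\qquad
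 \varrho^2|\ell_i|^2\le\eps^{-2}e^{-R}\zeta_i.
\end{equation}
Since $\Theta$ is nondecreasing in $s$,
\begin{equation}\label{jac}
\begin{gathered}
 \E|\ell_i'|^2\le h_i^2\frac{\Theta(w(s_i))e^{-\eps(s_i-R)}}{\eps W}
 \le e^{\eps R}h_i^2\,\PP(s>s_i)\le e^{\eps R}\phi_0^{-2}\Gamma_i,\\
 h_i^2\,\PP(s>s_i-R)\le e^{\eps R}\Gamma_i.
\end{gathered}
\end{equation}

\smallskip
\emph{Step 3: a smooth lower barrier.} Put
$l_s(z)=2\operatorname{Re}\sum\ell_i(s)z_i$. Let $\tilde w$ be given by
Lemma~\ref{twopoint} for $y_s$, $\min(s,0)$ and $\ell(s)$. For small $z$,
the map $s\mapsto s+l_s(z)$ is a bi-Lipschitz change of variable that fixes
all $s\ge-R$. Hence
\[
 W\ge\widetilde W:=\int_{\mathbb R}\Theta(\tilde w_+)\,e^{-\eps(s+l_s)}(1+l_s')\,ds,
\]
with equality at $(x_0,t_0)$. As $s\to-\infty$, we have
$\tilde w_+=O(e^{2s})$, and the derivatives of $\tilde w$ are $O(e^{-2s})$.
Since $q\ge5$, we may differentiate twice under the integral.

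The function $\log\widetilde W-\kappa v$ has a maximum at $(x_0,t_0)$. So
\begin{equation}\label{maxcond}
 \partial_i\log\widetilde W=p_i,\qquad
 \Box\log\widetilde W\ge\kappa(\eps_0-La_1).
\end{equation}
Put
\[
 Y_i=B\tilde w_i=N_i-Bu_i+\beta\ell_i,\qquad V_i=Y_i-p_i1_{s>s_i-R}.
\]
By \eqref{ell}, the logarithmic $z_i$-derivative of the integrand is
$V_i+p_i$. Its mean is $p_i$, so its variance is $\E|V_i|^2$. Since
$(\log\Theta)''\ge-B^2/q$,
\begin{equation}\label{variance}
 -\Box\log\widetilde W\ge\sum_ia_i\Bigl(\E|V_i|^2-\frac1q\E|Y_i|^2-\E|\ell_i'|^2\Bigr)
 -\E[B\,\Box\tilde w].
\end{equation}

\smallskip
\emph{Step 4: the gain from large scales.} We claim that, for large $K$,
\begin{equation}\label{gain}
 (\E|V_i|^2)^{1/2}\ge(1-C\sqrt\eps)\,\Gamma_i^{1/2}-1.
\end{equation}
If $h_i>|p_i|$, then $h_i\le2\kappa e^{\nu v}$. So \eqref{small} gives
\[
 \Gamma_i\le C_\kappa K^{-1}h_i^{2+\eps}e^{-\kappa v/2}\le1,
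\]
and there is nothing to prove.

Suppose that $h_i=|p_i|$. Since $u_i=p_i/\kappa+\psi_i$, for $s>s_i$ we have
\[
 V_i=N_i-(1+B/\kappa)p_i-B\psi_i,\qquad\text{hence}\qquad
 |V_i|\ge\phi h_i-|N_i|.
\]
For $s_i<s<0$ we have $|N_i|^2\le C\beta h_i^2$. For $s\ge0$ we have
$|N_i|\le CB$. Thus \eqref{beta} and \eqref{small} give
$\E[|N_i|^21_{s>s_i}]\le C\eps\Gamma_i+1$. The triangle inequality in
$L^2(\PP)$ proves \eqref{gain}.

\smallskip
\emph{Step 5: the cost of moving the scale.} By Lemma~\ref{twopoint} and
\eqref{dictionary},
\[
 B\,\Box\tilde w\le C\bigl(B\min(1,e^{2s/3})+\beta+\mathcal R\bigr),
\]
where
\[
 \mathcal R=\varrho^2\sum_{j,k}\min(a_j,a_k)|\ell_j|^2|N_k|^2
 +\beta^2\varrho^2\sum_ka_k|\ell_k|^4.
\]
For large $K$, the first two terms have bounded expectation, by
\eqref{small} and \eqref{beta}. The definition of $V_k$ gives
\begin{equation}\label{N}
 |N_k|\le|V_k|+3\phi h_k+\beta h_k/\eps.
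\end{equation}
If $h_k\ge h_j$, then $\zeta_k\ge\zeta_j$. So in all cases
\[
 \min(a_j,a_k)\,\zeta_jh_k^2\le a_j\zeta_jh_j^2+a_k\zeta_kh_k^2.
\]
Since $\mathcal R$ vanishes for $s\ge-R$, \eqref{ell}, \eqref{N} and
\eqref{tail} yield
\begin{equation}\label{cost}
 \E\mathcal R\le C\eps^{-4}e^{-R}\sum_ia_i\bigl(\E|V_i|^2+\Gamma_i\bigr).
\end{equation}

As $\eps\to0$, we have $\eps^{-4}e^{-R}\to0$ and $e^{\eps R}\to1$. Insert
\eqref{jac} and \eqref{cost} into \eqref{variance}. We obtain
\[
 -\Box\log\widetilde W\ge\sum_ia_i\Bigl[\Bigl(1-\frac2q-o(1)\Bigr)\E|V_i|^2
 -\Bigl(\phi_0^{-2}+\frac2q+o(1)\Bigr)\Gamma_i\Bigr]-C,
\]
where $o(1)\to0$ as $\eps\to0$, uniformly in $\kappa$. Now use
$\phi_0>1$ and \eqref{gain}. We can fix $q$ and $\eps$ so that
\[
 -\Box\log\widetilde W\ge c\sum_ia_i\bigl(\E|V_i|^2+\Gamma_i\bigr)-C_1,
\]
with $c>0$ and $C_1$ independent of $\kappa$. Fix $\kappa\ge C_1/\eps_0$.
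Then \eqref{maxcond} and $a_i\ge a_1>0$ give
\begin{equation}\label{bounded}
 \sum_i\bigl(\E|V_i|^2+\Gamma_i\bigr)\le\kappa L/c.
\end{equation}

\smallskip
\emph{Step 6: conclusion.} Let $s_*=-C_2-\log v$, with $C_2\ge1$ large. For
$s\le s_*$, the number $\sd_0\le e^{2s}\nu v$ is small. So
$\sd_0\le C\sum_{k\ge1}|\sd_k|^2$, and hence
\[
 \beta e^{-2s}\le\beta\varrho^{-2}\le C|N|^2.
\]
Also $e^s\le\zeta_k$ for $s\le0$. Thus \eqref{N}, \eqref{tail} and
\eqref{bounded} give
\[
 \E[\beta e^{-s}1_{s\le s_*}]\le C\sum_k\E[\zeta_k|N_k|^21_{s\le-1}]\le C_\kappa.
\]
By \eqref{beta} and \eqref{small},
\[
 \eps=\E\beta\le C_\kappa e^{s_*}+\eps\,\PP(s>s_*)
 \le C_\kappa e^{-C_2}+C_\kappa K^{-1}e^{\eps C_2}.
\]
Fix $C_2$ so that the first term is at most $\eps/2$. This bounds $K$,
independently of $t_1$.
\end{proof}

\subsection{The second-order estimate}

\begin{proposition}\label{C2}
We have $\lambda_1\le Ce^{Cv}$ on $(X\setminus Z)\times[0,\infty)$.
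\end{proposition}

\begin{proof}
Let $\kappa$ be a new large constant. On $(X\setminus Z)\times[0,t_1]$ put
\[
 \Lambda=\sup\frac{\lambda_1}{ve^{\kappa v}},\qquad
 \mathcal W=\Lambda e^{\kappa v}.
\]
We suppose that $\Lambda$ is large and derive a contradiction.

\emph{Interpolation.} By Proposition~\ref{holder} and the gradient bound for
$\psi_0$, we have $v\le v(x)+2$ on the ball of radius $ce^{-Cv(x)}$ about
$x$. Here $c$ and $C$ do not depend on $\kappa$. On this ball,
$|\Delta u|\le C_\kappa v(x)\mathcal W(x)$. For a smaller radius $r$, apply
the Harnack inequality and the interior gradient estimate to the
nonnegative function $u(x)+Ce^{Cv(x)}r^\gamma-u$. At $x$ this gives
\[
 |\partial u|\le Ce^{Cv}r^{\gamma-1}+C_\kappa v\mathcal Wr.
\]
Take $r=ce^{-Cv}\mathcal W^{-1/(2-\gamma)}$. Then
$|\partial u|^2\le C_\kappa e^{Cv}\mathcal W^{1-\gamma/2}$. With
$\eta=\gamma/8$ and $\kappa$ large, it follows that
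\begin{equation}\label{interp}
 1+|\partial u|^2+|\partial v|^2\le C_\kappa\mathcal W^{1-2\eta}.
\end{equation}

\emph{The test function.} Put $g=\mathcal W^{\eta-1}$ and
$\Pi=g|\partial u|^2$, so that $\Pi\le C_\kappa\mathcal W^{-\eta}$. Consider
\[
 \Phi=\log\lambda_1-\kappa v-\log v+\Pi.
\]
For large $\Lambda$, its maximum is attained at a positive time, at a point
where $\lambda_1\ge\mathcal W/e$. There we replace $\lambda_1$ by
$\tilde\lambda$.

Let $\mathcal H=\sum_{i,k}a_i(|u_{ki}|^2+|u_{k\bar i}|^2)$. Differentiating
\eqref{flow} once gives
\[
 \Box|\partial u|^2\le-\mathcal H+C(1+|\partial u|^2).
\]
We also have
$\bigl|\partial|\partial u|^2\bigr|_a^2\le2|\partial u|^2\mathcal H$ and
$\Box v\ge-L$. So Cauchy--Schwarz gives, for large $\Lambda$,
\[
 \Box\Pi\le-\tfrac12g\mathcal H+4\kappa^2\Pi|\partial v|_a^2+1.
\]
The equation $\partial\Phi=0$ gives
$|\partial_i\log\tilde\lambda|\le3\kappa|v_i|+g\bigl|\partial_i|\partial u|^2\bigr|$.
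By Lemma~\ref{eigen} and \eqref{barrier},
\begin{align*}
 0\le\Box\Phi\le{}&C-\kappa\eps_0+(\kappa+1)La_1-(\tfrac12-C\Pi)g\mathcal H
 -(v^{-2}-4\kappa^2\Pi)|\partial v|_a^2\\
 &+C\kappa^2\sum_i\Bigl(a_1+a_i\frac{|\lambda_i|}{\lambda_1}\Bigr)|v_i|^2.
\end{align*}

Put $\Pi'=|\partial v|^2/(g\lambda_1^2)$. By \eqref{interp},
$\Pi'\le C_\kappa\mathcal W^{-3\eta}$. The last term above is at most
\[
 C\kappa^2\Pi'\,ga_1\lambda_1^2+\tfrac1{16}g\sum_ia_i\lambda_i^2
 +C\kappa^4\Pi'|\partial v|_a^2.
\]
Moreover $\mathcal H\ge\frac12\sum a_i\lambda_i^2-C$, and
$v^2(\Pi+\Pi')\le C_\kappa\Lambda^{-\eta}$. For large $\Lambda$ we are left
with
\[
 0\le C-\kappa\eps_0+a_1\bigl((\kappa+1)L-\tfrac1{16}g\lambda_1^2\bigr),
\]
where $C$ does not depend on $\kappa$. Fix $\kappa>C/\eps_0$. Since
$g\lambda_1^2\ge e^{-2}\Lambda$, this is impossible for large $\Lambda$.
\end{proof}

\subsection{Proof of the main theorem}

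\begin{proof}[Proof of Theorem~\ref{main}\textup{(c)}]
Recall that $v\le C(1+|\psi_0|)$. Propositions~\ref{C0} and \ref{C2} give
\[
 \psi_0-C\le u-M\le0,\qquad|\theta_u|_\chi\le Ce^{-C\psi_0},
\]
uniformly in time. The interior parabolic estimates then bound $\theta_u$ in
every $C^k$ norm on compact subsets of $X\setminus Z$, again uniformly in
time. These bounds pass to the time averages, and by Lemma~\ref{speed} to
$S$. Thus $S$ is smooth on $X\setminus Z$. It takes values in $\C$ there,
because $G(S)=f>0$. The growth statements follow from {\L}ojasiewicz's
inequality $\psi_0\ge C\log\dist(\cdot,Z)-C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Proposition~\ref{fujita} and \eqref{morse2}, the function
$t\mapsto\vol(\alpha+t[\chi])$ is continuous. It vanishes for $t\ll0$, by
the trace bound, and it tends to infinity with $t$. Where it is positive the
volume is attained, so it is strictly increasing there. Let $t_*$ be the
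unique solution of $\vol(\alpha+t_*[\chi])=\int f$. There is no subsolution
for $t<t_*$. For $t=t_*$ every subsolution is a solution, and
Theorem~\ref{main} applies.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}[Hessian and Hessian quotient equations]
Let $2\le k\le n$, and let $\alpha$ be $k$-big, that is, $G$-big for
$G=\sigma_k$. Every big class has this property. Theorem~\ref{main} gives a
unique $k$-positive current in $\alpha$ with $\sigma_k(S)=\vol(\alpha)$. It
is smooth on a nonempty Zariski open set.

Now let $1\le l<k$. For $c>0$, the equation $\sigma_k=c\,\sigma_l$ is one of
those in \cite{FM}, with component
$\C_c=\Gamma_k\cap\{\sigma_k>c\,\sigma_l\}$. Let $c_*$ be the supremum of
those $c$ for which $\alpha$ contains a subsolution. The function
$(\sigma_k/\sigma_l)^{1/(k-l)}$ is concave and homogeneous of degree one on
$\Gamma_k$. So adding $\eps I$ raises it by at least a fixed multiple of
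$\eps$, and it is bounded by a multiple of the trace. It follows that
$0<c_*<\infty$, and that $t_*=0$ for $c=c_*$.

By Corollary~\ref{cor}, $\alpha$ contains a unique subsolution at $c_*$.
Outside a proper analytic subset it is a smooth solution of
$\sigma_k=c_*\sigma_l$. This is the analogue, for all Hessian quotients, of
the solution of the $J$-equation at the minimal slope \cite{DMS,Liu}.
\end{example}

\begin{example}[An unstable class]
Let $X$ be the blow-up of $\mathbb P^n$ at a point, with hyperplane class
$H$ and exceptional divisor $E$. Let $\chi$ be any K\"ahler form, and take
$\alpha=H+E$ and $2\le k<n$. A form in $\Gamma_k$ has positive trace on
every complex hyperplane, whereas
\[
 \int_E\alpha\wedge\chi^{n-2}<0.
\]
So $\alpha$ is not semistable for $\sigma_k$. On the other hand,
$\alpha=(H-\frac12E)+\frac32E$ contains a model current with poles only
along $E$. Hence, for every smooth positive density of mass $\vol(\alpha)$,
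the $k$-Hessian equation has a unique solution in $\alpha$, and this
solution is smooth on $X\setminus E$.
\end{example}

\begin{thebibliography}{99}
\bibitem{ABC} G.~Alberti, S.~Bianchini and G.~Crippa, \emph{On the
$L^p$-differentiability of certain classes of functions}, Rev. Mat. Iberoam.
\textbf{30} (2014).
\bibitem{Ber} R.~Berman, \emph{From Monge--Amp\`ere equations to envelopes
and geodesic rays in the zero temperature limit}, Math. Z. \textbf{291}
(2019).
\bibitem{Bou} S.~Boucksom, \emph{On the volume of a line bundle}, Internat.
J. Math. \textbf{13} (2002).
\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties
of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).
\bibitem{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi,
\emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math.
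\textbf{205} (2010).
\bibitem{CNX} G.~Chen, S.~Nie and Y.~Xu, \emph{A numerical criterion for
complex Hessian type equations on projective manifolds}, arXiv:2608.03815.
\bibitem{Chi} I.~Chiose, \emph{The K\"ahler rank of compact complex
manifolds}, J. Geom. Anal. \textbf{26} (2016).
\bibitem{CV} P.~Constantin and V.~Vicol, \emph{Nonlinear maximum principles
for dissipative linear nonlocal operators and applications}, Geom. Funct.
Anal. \textbf{22} (2012).
\bibitem{DMS} V.~Datar, R.~Mete and J.~Song, \emph{Minimal slopes and
bubbling for complex Hessian equations}, arXiv:2312.03370.
\bibitem{DK} S.~Dinew and S.~Ko{\l}odziej, \emph{Liouville and Calabi--Yau
type theorems for complex Hessian equations}, Amer. J. Math. \textbf{139}
(2017).
\bibitem{FM} H.~Fang and B.~Ma, \emph{Spectral G\aa rding elliptic
equations}, arXiv:2610.15434.
\bibitem{FLZZ1} J.~Fu, X.~Li, D.~Zhang and Z.~Zhang, \emph{Nakai--Moishezon
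type criteria for Hessian type equations on compact K\"ahler manifolds},
arXiv:2609.40238.
\bibitem{FLZZ2} J.~Fu, X.~Li, D.~Zhang and Z.~Zhang, \emph{On semistable
Hessian type equations}, arXiv:2611.41861.
\bibitem{GS} B.~Guo and J.~Song, \emph{Stability and gradient estimates for
fully nonlinear elliptic equations on Hermitian manifolds},
arXiv:2609.39726.
\bibitem{GM} R.~Guyett and R.~Mc\,Gowan, \emph{Regularity of solutions to
complex Monge--Amp\`ere equations in big classes}, arXiv:2611.23094.
\bibitem{HMW} Z.~Hou, X.-N.~Ma and D.~Wu, \emph{A second order estimate for
complex Hessian equations on a compact K\"ahler manifold}, Math. Res. Lett.
\textbf{17} (2010).
\bibitem{IL} H.~Ishii and P.-L.~Lions, \emph{Viscosity solutions of fully
nonlinear second-order elliptic partial differential equations},
J. Differential Equations \textbf{83} (1990).
\bibitem{Kis} C.~O.~Kiselman, \emph{The partial Legendre transformation for
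plurisubharmonic functions}, Invent. Math. \textbf{49} (1978).
\bibitem{Lin} C.-M.~Lin, \emph{On the solvability of general inverse
$\sigma_k$ equations}, arXiv:2310.05339.
\bibitem{Liu} J.~Liu, \emph{The $J$-equation at the birational minimal
slope}, arXiv:2609.28411.
\bibitem{PT} D.~H.~Phong and T.~D.~T\^o, \emph{Fully non-linear parabolic
equations on compact Hermitian manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{54} (2021).
\bibitem{Pop} D.~Popovici, \emph{Sufficient bigness criterion for
differences of two nef classes}, Math. Ann. \textbf{364} (2016).
\bibitem{Sz} G.~Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on
compact Hermitian manifolds}, J. Differential Geom. \textbf{109} (2018).
\bibitem{TWWY} V.~Tosatti, Y.~Wang, B.~Weinkove and X.~Yang,
\emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex
and almost complex geometry}, Calc. Var. Partial Differential Equations
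\textbf{54} (2015).
\bibitem{Tsuji} H.~Tsuji, \emph{Existence and degeneration of
K\"ahler--Einstein metrics on minimal algebraic varieties of general type},
Math. Ann. \textbf{281} (1988).
\bibitem{WN} D.~Witt Nystr\"om, \emph{Duality between the pseudoeffective
and the movable cone on a projective manifold}, with an appendix by
S.~Boucksom, J. Amer. Math. Soc. \textbf{32} (2019).
\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge--Amp\`ere equation. I}, Comm. Pure Appl.
Math. \textbf{31} (1978).
\end{thebibliography}

\end{document}
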